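\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{mdframed}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\be}{\mathbf e}
\newcommand{\bx}{\mathbf x}
\newcommand{\err}{\mathrm{err}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{Failure of the Euler hydrodynamic limit for a single species:\\
prescribed random outcomes near symmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An ergodic lattice gas with one conservation law is expected to obey a law of large numbers in the Euler scaling, also after shocks appear. We show that this is false. Given any finite set of densities, we construct a single-species, nearest-neighbour exclusion process on $\Z$ with translation invariant rates of finite range that preserves all Bernoulli measures. Started from a step profile, it develops, with positive probability for each of the given densities, an expanding plateau close to that density and keeps it forever. The rates are arbitrarily close to those of symmetric simple exclusion. The conclusion is stable under all uniformly small changes of the rates and holds for an open set of Riemann data. The proof combines a compactness argument for local equilibrium with barriers for the height function and a Lyapunov functional.
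\end{abstract}

\section{Introduction}

The equations of fluid mechanics rest on the belief that a large system of particles behaves deterministically on the macroscopic scale. For stochastic lattice gases this belief is usually based on three properties:
\begin{enumerate}
\item the dynamics is local and translation invariant;
\item it is ergodic once the conserved quantities are fixed;
\item its equilibria form a family without phase transitions.
\end{enumerate}
We examine it in the simplest class of models having all three. Here $(\sigma_x\eta)(y)=\eta(x+y)$, and $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. A function is \emph{local} if it depends on finitely many sites.

\begin{mdframed}
\noindent{\bf Exclusion process with speed change}
\begin{equation}\label{gen}
Lf(\eta)=\sum_{x\in\Z}c(\sigma_x\eta)\big[f(\eta^{x,x+1})-f(\eta)\big],
\qquad \eta\in\{0,1\}^\Z,\quad c>0\ \text{local}.
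\end{equation}
{\bf Equilibria.} The Bernoulli product measures $\nu_\rho$, $0\le\rho\le1$, are invariant.

\smallskip\noindent
{\bf Riemann data.} The variables $\eta_0(x)$ are independent, with mean $\rho_-$ for $x\le0$ and $\rho_+$ for $x\ge1$.
\end{mdframed}

The \emph{hydrodynamic limit} is the assertion that $N^{-1}\sum_x\eta_{Nt}(x)\delta_{x/N}$ converges in probability to a deterministic profile $\rho(t,x)\,dx$. The profile is expected to be the entropy solution of $\partial_t\rho+\partial_x j(\rho)=0$, where $j(\rho)$ is the mean current under $\nu_\rho$; see Spohn \cite{Sp} and Kipnis and Landim \cite{KL}.

For attractive, that is order preserving, dynamics this is a theorem. We refer to Rost \cite{Ro}, Rezakhanlou \cite{Re}, Sepp\"al\"ainen \cite{Se}, Bahadoran et al.\ \cite{BGRS}, and the recent work of Saada, Sau and Shapira \cite{SSS}. Without attractiveness, the relative entropy method of Yau \cite{Y} gives the limit while the solution is smooth. Fritz \cite{F} and Fritz and T\'oth \cite{FT} went beyond shocks by compensated compactness, but they add a symmetric dynamics whose strength diverges with $N$. For a fixed non-attractive process \eqref{gen} in the presence of shocks, the general problem has remained open. We are aware of no published proof or counterexample.

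Our goal is to show that the answer is negative, already at the level of the law of large numbers. Moreover, the competing outcomes can be prescribed. Let $\A\subset(0,1)$ be any finite set. We construct one process and one speed $v>0$ such that, starting from $\rho_-=0$, $\rho_+=1$, for \emph{each} $a\in\A$ the density stays close, with positive probability and for all large times, to
\begin{equation}\label{prof}
\rho_a(t,x)=\begin{cases}0,&x<-vt/a,\\ a,&-vt/a<x<vt/(1-a),\\ 1,&x>vt/(1-a).\end{cases}
\end{equation}
The precise statement is Theorem \ref{main}. Spontaneous symmetry breaking is known for driven systems with two species and open boundaries, see Evans et al.\ \cite{EFGM}. In our example there is one species, there is no boundary, and all rates are close to $1$.

The mechanism is the following. We arrange that the flux has narrow spikes which a shock can switch off. Because the spikes are narrow, this is compatible with exact invariance of the Bernoulli measures. A plateau of density $a$ then sustains the two shocks that bound it. The difficulty is that all rates are positive, so that every finite piece of every other plateau is created infinitely often. We must show that such nuclei are always destroyed.

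Shocks selected by small scale effects, and their nucleation, are familiar in the theory of conservation laws, see LeFloch \cite{LF} and LeFloch and Shearer \cite{LS}. Our local estimates use the exponential transform of G\"artner \cite{G}, see also Dembo and Tsai \cite{DT}. We combine it with a one-block argument in the spirit of \cite[Chapter 5]{KL} and with barriers as in the theory of viscosity solutions \cite{CIL}.

Section \ref{model} defines the process. In Section \ref{local} we compare its height function with deterministic barriers over short times. Section \ref{pers} proves that a large plateau persists forever with high probability. The main theorem is deduced in Section \ref{fail}, and Section \ref{concl} discusses its scope.

\section{Construction of the process}\label{model}

\subsection{Parameters}

Fix a non-empty finite set $\A\subset(0,1)$. Choose $b>0$ such that distinct points of $\A\cup\{0,1\}$ are at least $100b$ apart, and an integer $\ell\ge1/b$. The letter $C$ denotes constants that depend only on these choices. Let $w>0$ be small in terms of them, and put
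\[
\kappa=w^2,\qquad \delta=w^3,\qquad \omega=w^4,\qquad K=\lceil1/\delta\rceil .
\]
Further parameters will be fixed in this order: a block length $k$, a constant $\Lambda$, a time step $\tau$, a mesh size $\iota$, an inverse temperature $\beta$, and a large integer $R$. The last one determines the range of the rates. We set $\Gamma=\sqrt R$. It is convenient to work with rates close to $\Gamma$ and to divide them by $\Gamma$ at the end.

\subsection{Height function}

A height function of $\eta$ satisfies $h(x)-h(x-1)=\eta(x)$ and is interpolated linearly between integers. It evolves with the process: an exchange across $(x,x+1)$ changes $h(x)$ by $\Delta(\sigma_x\eta)$, where
\[
\Delta(\eta)=\eta(1)-\eta(0).
\]
The rescaled height $U(t,x)=R^{-1}h_{Rt}(Rx)$ has slopes in $[0,1]$. Its \emph{environment} at $(t,x)$ is the vector $\be(t,x)=(u^-,u^+,\bar u^-,\bar u^+)$ of its mean slopes on
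\[
[x-1,x],\qquad[x,x+1],\qquad[x-\ell,x],\qquad[x,x+\ell],
\]
respectively. The environment at $x=0$ is a local function $\be^R(\eta)$ of the configuration.

\subsection{Growth speed}

Fix smooth functions $B$ and $A_a$, $a\in\A$, from $[0,1]^4$ to $[0,1]$ such that
\begin{align*}
B=1\ \ &\text{if } u^-\ge3b\text{ and }u^+\le1-3b,\\
B=0\ \ &\text{if } u^-\le2b\text{ or }u^+\ge1-2b,\\
A_a=1\ \ &\text{if } u^-\le a+b,\ u^+\ge a-b,\text{ and }\big(\bar u^-\ge a-15b\text{ or }\bar u^+\le a+15b\big),\\
A_a=0\ \ &\text{if } u^-\ge a+2b,\text{ or }u^+\le a-2b,\text{ or }\big(\bar u^-\le a-20b\text{ and }\bar u^+\ge a+20b\big).
\end{align*}
Such functions exist because in each case the two sets are closed and disjoint. Their derivatives are bounded by $C$. Let $S$ be smooth and supported in $[-\omega,\omega]$, with $0\le S\le S(0)=1$. Put
\[
\mathcal S=\{a\pm10b:a\in\A\},\qquad
\mathcal H=\{a\pm13b:a\in\A\}\cup\{5b,1-5b\},
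\]
and define, for $p\in\R$,
\begin{equation}\label{W}
W(p,\be)=\delta\sum_{a\in\A}A_a(\be)S(p-a)+B(\be)\sum_{\alpha\in\mathcal S}S(p-\alpha)-\sum_{\alpha\in\mathcal H}S(p-\alpha).
\end{equation}
The summands have disjoint supports in $p$, so $|W|\le1$. The function $W$ is $C$-Lipschitz in $\be$. Let $V\ge1$ be a Lipschitz constant of $W$ in $p$.

Over short times $U$ will approximately solve $\partial_tU=W(\partial_xU,\be)$. Thus a segment of slope $a\in\A$ rises slowly, unless it lies inside a strong shock. A segment of slope $\alpha\in\mathcal S$ rises fast, until it meets an almost empty or almost full region. Local maxima of $U-\alpha x$, $\alpha\in\mathcal H$, are eroded fast.

All the conditions above keep their form if left and right are exchanged and every slope $p$ is replaced by $1-p$. This is what we mean below by symmetry.

\subsection{Jump rates}

Set
\[
P(p,\be)=\int_0^p\frac{W(q,\be)}{q(1-q)}\,dq,\qquad
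F(\eta)=P\Big(\frac1k\sum_{i=1}^k\eta(i),\,\be^R(\eta)\Big).
\]
Since the spikes are narrow and stay away from $0$ and $1$,
\begin{equation}\label{P}
|\partial_pP|\le C,\qquad|\nabla_\be P|\le C\omega .
\end{equation}
For $i\in\{0,1\}$ let $\zeta^i$ be obtained from $\eta$ by merging the sites $0,1$ into a single site with value $i$. That is, $\zeta^i(y)=\eta(y)$ for $y<0$, $\zeta^i(0)=i$, and $\zeta^i(y)=\eta(y+1)$ for $y>0$. Define
\begin{equation}\label{rates}
G(\eta)=\sum_{y\in\Z}\big[F(\sigma_y\zeta^1)-F(\sigma_y\zeta^0)\big],\qquad
c_R=\Gamma+\tfrac12\Delta G .
\end{equation}
The sum has finitely many non-zero terms. The function $G$ is local and does not depend on $\eta(0),\eta(1)$.

Let $n_j$ be the number of particles of $\eta$ on the $k-1$ sites of $[-j,-1]\cup[2,k-j]$, and put
\[
G_\be(\eta)=\sum_{j=0}^{k-1}\Big[P\Big(\frac{n_j+1}k,\be\Big)-P\Big(\frac{n_j}k,\be\Big)\Big].
\]

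\begin{Lemma}\label{drift}
For $k$ large and then $R$ large, $|G|\le C$ and
\[
|G(\eta)-G_{\be^R(\eta)}(\eta)|\le C\omega,\qquad
|u(1-u)\,\nu_u(G_\be)-W(u,\be)|\le\omega
\]
for all $\eta$, $\be$ and $u\in[0,1]$.
\end{Lemma}

\begin{proof}
We have $\sum_y|\be^R(\sigma_y\zeta^1)-\be^R(\sigma_y\zeta^0)|\le4$. By \eqref{P}, the changes of the second argument of $P$ contribute at most $C\omega$ to $G$. The first argument changes for $k$ values of $y$, and for these the environment is $\be^R(\eta)+O(k/R)$. This gives the first inequality, and $|G|\le C$ follows from \eqref{P}. Finally, $\nu_u(G_\be)$ is the derivative of the $k$-th Bernstein polynomial of $P(\cdot,\be)$. It converges to $\partial_pP(u,\be)$, uniformly in $(u,\be)$.
\end{proof}

In particular, $c_R>0$ for large $R$.

\begin{Proposition}[Equilibria]\label{inv}
The process with rates $c_R$ preserves every $\nu_\rho$.
\end{Proposition}

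\begin{proof}
In Appendix \ref{app} we check that $\Delta G=\Pi\circ\sigma_1-\Pi$ for a local function $\Pi$. Let $f$ be local and $n$ large. Exchanges preserve $\nu_\rho$, and $c_R(\eta^{0,1})-c_R(\eta)=-\Delta G$. Hence
\[
\nu_\rho(Lf)=-\nu_\rho\Big(f\sum_{|x|\le n}(\Delta G)\circ\sigma_x\Big)
=\nu_\rho\big(f\,(\Pi\circ\sigma_{-n}-\Pi\circ\sigma_{n+1})\big)=0,
\]
because both translates of $\Pi$ are independent of $f$. This is the criterion for invariance in \cite[Chapter I]{L}.
\end{proof}

We call a local function $c$ \emph{admissible} if $|c-c_R|\le\omega$. From now on the process has arbitrary admissible rates, of any range, and all estimates are uniform in this class. Since $c\le2\Gamma$, the number of exchanges across a bond during a time $t$ is dominated by a Poisson variable of mean $2\Gamma t$.

\section{Comparison with barriers}\label{local}

In this section $o(1)$ refers to $R\to\infty$ and is uniform in the initial configuration. We put
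\[
\Lambda=V^2/\omega,\qquad\theta=\Lambda/\Gamma,
\]
and let $s\in[R^{-1/4},2R^{-1/4}]$. Then $\Gamma s\to\infty$, $\theta\Gamma s\to0$ and $\theta R=\Lambda\sqrt R$.

\subsection{Local equilibrium}

We use one classical fact \cite[Chapter VIII, Section 1]{L}: every invariant probability measure of the symmetric simple exclusion process on $\Z$ is a mixture of the measures $\nu_u$.

\begin{Lemma}\label{block}
Uniformly for $\psi$ in a bounded set of functions of $\eta(-k),\dots,\eta(k+1)$,
\[
\frac1s\int_0^s\E\,\psi(\eta_t)\,dt\le\max_{0\le u\le1}\nu_u(\psi)+o(1).
\]
\end{Lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $R\to\infty$. By compactness we may assume that $\psi$ converges and that the time averaged laws $\mu_R$ converge weakly to some $\mu$. Let $L_0$ be the generator \eqref{gen} with $c=1$. For local $f$ we have $|\mu_R(Lf)|\le2\|f\|_\infty/s$, while $Lf-\Gamma L_0f$ stays bounded. Dividing by $\Gamma$ gives $\mu(L_0f)=0$. Thus $\mu$ is a mixture of Bernoulli measures, a contradiction.
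\end{proof}

\subsection{An exponential supermartingale}

Upper and lower signs are to be read separately. For a function $\phi(t,x)$ put
\[
Y(t)=\sum_{x\in\Z/R}\exp\big(\pm\theta R\,(U-\phi)(t,x)\big).
\]

\begin{Lemma}\label{super}
There is a constant $C_0\le C$ with the following property. Suppose that the first and second derivatives of $\phi$ are bounded independently of $R$, that $Y(0)<\infty$, and that
\begin{equation}\label{cond}
\pm\big(W(\partial_x\phi,\be)-\partial_t\phi\big)\le-C_0\omega\qquad\text{at }t=0,\text{ for all }x .
\end{equation}
Then $\E\,Y(s/R)\le Y(0)$ for $R$ large, depending only on the bounds for the derivatives.
\end{Lemma}

\begin{proof}
We use microscopic time $t\in[0,s]$ and sites $y\in\Z$. Let $Y_y$ be the term with $x=y/R$. Let $p_y,q_y,\be_y$ be the values of $\partial_x\phi,\partial_t\phi,\be$ at $(0,y/R)$. Write $\lambda=\pm\theta$, $\Delta_y=\Delta(\sigma_y\eta)$, $G_y=G(\sigma_y\eta)$ and $\bar\eta_y=\eta(y+1)-p_y$.

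Only the exchange across $(y,y+1)$ affects $Y_y$. Expanding $e^{\lambda\Delta_y}-1$ gives
\[
(\partial_t+L)Y_y=\Big[\Gamma\lambda\Delta_y+\tfrac12\Gamma\theta^2\Delta_y^2+\lambda\big(\tfrac12\Delta_y^2G_y-q_y\big)+\theta\big(O(\omega)+o(1)\big)\Big]Y_y .
\]
Next, $\Delta_y=\bar\eta_y-\bar\eta_{y-1}+O(1/R)$ and $Y_{y+1}=Y_y\exp(\lambda\bar\eta_y+O(\theta/R))$. Summation by parts yields
\[
\sum_y\Delta_yY_y=-\lambda\sum_y\bar\eta_y^2\,Y_y+O(\theta^2+R^{-1})\sum_yY_y .
\]
Since $\Gamma\theta=\Lambda$ and $\Gamma(\theta^2+R^{-1})\to0$, we obtain
\[
\sum_y(\partial_t+L)Y_y=\theta\sum_y\Big[-\Lambda\big(\bar\eta_y^2-\tfrac12\Delta_y^2\big)\pm\big(\tfrac12\Delta_y^2G_y-q_y\big)+O(\omega)+o(1)\Big]Y_y .
\]

Since $\theta\Gamma s\to0$, the Poisson bound shows that $Y_y(t)/Y_y(0)\to1$ in $L^2$, uniformly in $y$ and $t\le s$. Likewise the environment at $y/R$ differs from $\be_y$ by $o(1)$ in $L^2$. These bounds justify summing Dynkin's formula over $y$. They allow us to replace $Y_y(t)$ by $Y_y(0)$ and, by Lemma \ref{drift}, $G$ by $G_{\be_y}$.

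After these replacements the bracket is a function of the sites $y-k,\dots,y+k+1$. Under $\nu_u$ the mean of $\bar\eta_y^2-\frac12\Delta_y^2$ is $(u-p_y)^2$. By Lemma \ref{drift} the mean of the bracket is therefore at most
\[
-\Lambda(u-p_y)^2\pm\big(W(u,\be_y)-q_y\big)+C\omega
\le\pm\big(W(p_y,\be_y)-q_y\big)+\frac{V^2}{4\Lambda}+C\omega .
\]
For a suitable $C_0$ this is at most $-\omega$, for every $u$. Lemma \ref{block}, applied at each $y$, completes the proof.
\end{proof}

\subsection{Short time comparison}

\begin{mdframed}
\begin{Proposition}\label{comp}
There is $\tau_0>0$ such that the following holds for each fixed $\tau\in(0,\tau_0]$, with $r=4V\tau$. Let $x\in\R$ and $|x_*-x|\le\tau$. Let $\varphi(t,y)$ be Lipschitz on $\R^2$, with $(\partial_y\varphi,\partial_t\varphi)$ almost everywhere in a closed convex set $\mathcal K\subset[0,1]\times[-1,1]$. Assume
\[
\pm\big(W(p,\be(0,x))-q\big)\le0\ \text{ for }(p,q)\in\mathcal K,\qquad
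\pm(U-\varphi)(0,y)\le0\ \text{ for }|y-x|\le r .
\]
Then
\[
\pm(U-\varphi)(\tau,x_*)\le C\omega\tau+\xi,
\]
where $\xi\ge0$ and $\E\,e^{\beta\xi}=1+o(1)$ for every fixed $\beta>0$, uniformly in $x,x_*,\varphi$.
\end{Proposition}
\end{mdframed}

\begin{proof}
Choose $s$ so that $\tau$ is one of the times $t_j=js/R$. Let $\phi$ be the mollification in $(t,y)$, on the scale $\omega\tau/V$, of
\[
\varphi(t,y)\pm\big[2(|y-x|-r+Vt)_++C_1\omega t\big].
\]
Mollification changes this function by at most $C\omega\tau$. Both $U$ and $\varphi$ have slopes in $[0,1]$, so
\[
\pm(U-\phi)(0,y)\le C\omega\tau-(|y-x|-r)_+,\qquad Y(0)\le CR\,e^{C\theta R\omega\tau}.
\]
For $0\le t\le\tau$ we have
\[
(\partial_y\phi,\partial_t\phi)=\big(p+2\vartheta',\ q\pm(2V\vartheta+C_1\omega)\big),\qquad(p,q)\in\mathcal K,\quad|\vartheta'|\le\vartheta\le1,
\]
and $\vartheta=1$ if $|y-x|\ge2r$. In that outer region the left side of \eqref{cond} is at most $2-2V-C_1\omega$, whatever the environment. In the inner region it is at most
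\[
\pm\big(W(p,\be(t,y))-q\big)-C_1\omega\le C|\be(t,y)-\be(0,x)|-C_1\omega .
\]

Stop at the first $t_j$ for which $|\be(t_j,y)-\be(0,x)|>\omega$ for some $|y-x|\le2r$. For a suitable $C_1\le C$, Lemma \ref{super} and the Markov property show that the stopped sequence $Y(t_j)$ is a supermartingale. By the maximal inequality, for every $z>0$ the bound
\begin{equation}\label{doob}
\pm(U-\phi)(t_j,y)\le C\omega\tau+z+O(1/R)
\end{equation}
holds for all $y$ and all $t_j\le\tau$ up to the stopping time, outside an event of probability $CRe^{-\theta Rz}$.

To control the stopping time, apply this construction at an arbitrary point $y_0$ with
\[
\varphi=U(0,y_0)+t+(y-y_0)_+\qquad\text{or}\qquad\varphi=U(0,y_0)-t-(y_0-y)_+ .
\]
Since $|W|\le1$, no stopping is needed for these two functions. We get
\begin{equation}\label{crude}
\mathbb P\Big(\max_{t_j\le\tau}|U(t_j,y_0)-U(0,y_0)|>C\tau+z\Big)\le CRe^{-\theta Rz}.
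\end{equation}
Use \eqref{crude} on a $\tau$-net of $[x-\ell-2r,x+\ell+2r]$. With probability $1-o(1)$ it gives $|\be(t_j,y)-\be(0,x)|\le CV\tau$ for all $t_j\le\tau$ and $|y-x|\le2r$. This is at most $\omega$ if $\tau_0$ is small, and then no stopping occurs.

Since $|\phi-\varphi|(\tau,x_*)\le C\omega\tau$, estimate \eqref{doob} shows that $\xi=(\pm(U-\varphi)(\tau,x_*)-C\omega\tau)_+$ tends to $0$ in probability. Also $\xi\le|U(\tau,x_*)-U(0,x_*)|+\tau$. By \eqref{crude}, $e^{\beta\xi}$ is uniformly integrable for large $R$.
\end{proof}

\subsection{One-step estimates}

We now fix the remaining parameters. Take $\tau$ with $K\tau\le\tau_0$ and $4r\le\omega$. Take $\iota\le\omega\tau$ with $1/\iota\in\mathbb N$, and let $\G=\iota\Z$. Finitely many counting factors, depending only on the parameters chosen so far, will occur below. Take $\beta$ so large that each of them is at most $e^{\beta w\omega\tau}$. Finally take $R$ so large that Proposition \ref{comp}, for both time steps $\tau$ and $K\tau$, gives $\E\,e^{12\beta\xi}\le2$.

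Let $\F_n$ be the history up to the rescaled time $n\tau$, and write
\[
U_n(x)=U(n\tau,x),\qquad U_n^p(x)=U_n(x)-px,\qquad\be_n(x)=\be(n\tau,x).
\]
The symbol $\xi$ denotes non-negative variables with $\E[e^{12\beta\xi}\,|\,\F_n]\le2$. We abbreviate $\err=C\omega\tau+\xi$.

\begin{Corollary}\label{step}
Let $x\in\G$ and $|q|\le1$. In (a) and (b), $x'$ is an $\F_n$-measurable point of $\G$ with $|x'-x|\le2r$.
\begin{itemize}
\item[(a)] If $W(\cdot,\be_n(x))\ge q$ on $[p-\mu,p+\mu]\subset[0,1]$, where $\mu\ge0$, then
\[
U^p_{n+1}(x)\ge U^p_n(x')+\mu|x'-x|+q\tau-\err .
\]
\item[(b)] If $p\in[0,1]$ and $W(p,\be_n(x))\le q$, then $U^p_{n+1}(x)\le U^p_n(x')+q\tau+\err$.
\item[(c)] Let $j\in\{1,K\}$ and $0\le\gamma\le1$, and let $g\in\G$ be a point nearest to $\gamma j\tau$. If $W(p,\be_n(x))\le\gamma(1-p)$ for all $p\in[0,1]$, then
\[
U^{1-b}_{n+j}(x+g)\le U^{1-b}_n(x)+(b\gamma+C\omega)j\tau+\xi .
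\]
If instead $W(p,\be_n(x))\le\gamma p$ on $[0,1]$, the same holds with $U^b$ in place of $U^{1-b}$ and $x-g$ in place of $x+g$.
\end{itemize}
\end{Corollary}

\begin{proof}
Apply Proposition \ref{comp} at time $n\tau$. For (a) take
\[
\varphi=py-\mu|y-x|+qt+\min_{|z-x|\le r}\big(U^p_n(z)+\mu|z-x|\big).
\]
For (b) take $\varphi=py+qt+\max_{|z-x|\le r}U^p_n(z)$. For (c) take, respectively,
\[
\varphi=U_n(x)+\gamma t+(y-x-\gamma t)_+,\qquad\varphi=U_n(x)+(y-x+\gamma t)_+,
\]
and $x_*=x\pm\gamma j\tau$. Rounding to $\G$ costs at most $C\iota\le C\omega\tau$.
\end{proof}

\section{Persistence of a plateau}\label{pers}

Fix $a\in\A$. The height function of \eqref{prof} and its concave conjugate are given by
\[
\varphi_a(D,x)=\max\{0,ax+D,x\},\qquad m_a(p)=\min\Big\{\frac pa,\frac{1-p}{1-a}\Big\},
\]
in the sense that $\inf_x(\varphi_a(D,x)-px)=Dm_a(p)$ for $p\in[0,1]$. Throughout this section we assume
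\begin{equation}\label{seed}
|U_0(x)-\varphi_a(D_0,x)|\le w(D_0+|x|)\qquad\text{for all }x,
\end{equation}
where $D_0$ is large in terms of all other parameters. \emph{High probability} means probability tending to $1$ as $D_0\to\infty$, uniformly under \eqref{seed}. Put
\[
D_n=D_0+\delta n\tau,\qquad m_n(p)=\inf_xU^p_n(x).
\]
Then $m_n$ is concave and $\omega n\tau\le wD_n$. The Poisson bound gives $U_n(x)-U_0(x)=o(|x|)$ almost surely, so all the sums below converge.

We repeatedly use the following form of the maximal inequality. Suppose that $X_n,g_n$ are adapted and $\E[e^{-\beta X_{n+1}}|\F_n]\le e^{-\beta(X_n+g_n)}$ before a stopping time $n_*$. Then, with probability at least $1-e^{-\beta z}$,
\begin{equation}\label{max}
X_n\ge X_0+\sum_{i<n}g_i-z\qquad\text{for all }n\le n_* .
\end{equation}

\subsection{The far field}

Let $p\in\{2w,1-2w\}$, so that $W(p,\cdot)=0$. Put $X_n=-\beta^{-1}\log\sum_{x\in\G}e^{-\beta U_n^p(x)}$. By \eqref{seed}, $X_0\ge-2wD_0$. Apply Corollary \ref{step}(a) with $\mu=q=0$. Each $x'$ arises from at most $Cr/\iota$ points $x$, so \eqref{max} applies with $g_i=-C\omega\tau$ and $z=wD_0$. With high probability,
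\begin{equation}\label{far}
m_n(2w)\ge-CwD_n,\qquad m_n(1-2w)\ge-CwD_n\qquad\text{for all }n .
\end{equation}

\subsection{Upper bounds for the two shocks}

We follow the shocks through the minima of $U^b_n$ and $U^{1-b}_n$. Introduce five levels
\[
p_{-2}=b,\quad p_{-1}=a-10b,\quad p_0=a,\quad p_1=a+10b,\quad p_2=1-b,
\]
and set
\[
M_n^\pm=-\frac1{\beta w}\log\sum_{x\in\G}e^{-\beta wU_n^{p_{\pm2}}(x)} .
\]
Let $\pi_n^\pm$ be the probability measure on $\G$ proportional to the terms of this sum. By \eqref{seed},
\begin{equation}\label{M0}
M_0^\pm\le\big(m_a(p_{\pm2})+Cw\big)D_0 .
\end{equation}

Let $Q\subset\G$ be an $\F_n$-measurable set on which $W(p,\be_n(x))\le\gamma(1-p)$ for all $p\in[0,1]$. In the sum defining $M^+_{n+j}$ keep only the points $x+g$ with $x\in Q$. Corollary \ref{step}(c) and Jensen's inequality give
\begin{equation}\label{fw}
M^+_{n+j}\le M_n^++\frac1{\beta w}\log\frac1{\pi_n^+(Q)}+(b\gamma+C\omega)j\tau+\xi .
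\end{equation}
Here $\xi$ is the average of the individual errors under $\pi_n^+(\cdot\,|\,Q)$. By Jensen's inequality it has the same exponential moment bound. The symmetric statement holds for $M^-$. We use \eqref{fw} in two ways.

First, let $Q=\{x:u^+(x)\ge1-2b\}$. On $Q$ we have $B=0$, so we may take $\gamma=\delta/(50b)$. Off $Q$ we have $U_n^{1-b}(x+1)<U_n^{1-b}(x)-b$. Hence the complement of $Q$ has mass at most $e^{-\beta wb}\le\frac12$, and
\begin{equation}\label{one}
M^\pm_{n+1}\le M^\pm_n+C\delta\tau+\xi\qquad\text{for every }n .
\end{equation}

Second, define
\begin{align*}
Q_n^+&=\{x\in\G:\ B(\be_n(x))=0\text{ and }A_{a'}(\be_n(x))=0\text{ for all }a'\in\A,\ a'>a\},\\
Q_n^-&=\{x\in\G:\ B(\be_n(x))=0\text{ and }A_{a'}(\be_n(x))=0\text{ for all }a'\in\A,\ a'<a\}.
\end{align*}
Call the time $n$ \emph{slow} if $\pi_n^\pm(Q_n^\pm)\ge e^{-\beta\kappa\tau}$ for both signs. On $Q_n^+$ we may take $\gamma=\delta/(1-a-\omega)$, and on $Q_n^-$ we may take $\gamma=\delta/(a-\omega)$. At a slow time the logarithmic term in \eqref{fw} is at most $w\tau\le w\delta K\tau$. Thus
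\begin{equation}\label{long}
M^\pm_{n+K}\le M^\pm_n+\big(m_a(p_{\pm2})+Cw\big)\delta K\tau+\xi\qquad\text{for slow }n .
\end{equation}

Each error $\xi$ in \eqref{one} and \eqref{long} is $\F_{n+K}$-measurable. Split the times into residue classes modulo $K$ and apply \eqref{max} to minus the sum of the errors in each class, with $z=wD_0/K$. With high probability, for every $n$, all errors started before time $n$ add up to at most $CwD_n$.

Let $N_n$ be the number of non-slow times before $n$. Go from $0$ to $n$ by a step of length $K$ whenever the current time is slow and the step does not pass $n$, and by a step of length $1$ otherwise. There are at most $N_n+K$ short steps. By \eqref{M0}, \eqref{one} and \eqref{long},
\[
M_n^\pm\le\big(m_a(p_{\pm2})+Cw\big)D_n+C\delta\tau N_n ,
\]
and in particular $M_n^\pm\le CD_n$.

We convert this into a bound for $m_n$. Let $p=p_{\pm2}$. By \eqref{far}, $U_n^p(x)\ge\frac b2|x|-CwD_n$, and hence
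\[
U_n^p(x)\ge(1-w)m_n(p)+w\big(\tfrac b2|x|-CwD_n\big).
\]
Summing exponentials gives $(1-w)m_n(p)\le M_n^\pm+wD_n$ for large $D_0$. Concavity and \eqref{far} extend each of these two bounds linearly over $[b,1-b]$. We conclude that, with high probability,
\begin{equation}\label{upper}
m_n(p)\le\big(m_a(p)+Cw\big)D_n+C\delta\tau N_n\le CD_n\qquad\text{for all }n\text{ and }p\in[b,1-b].
\end{equation}

\subsection{A Lyapunov functional}

It remains to show that the plateau keeps growing and that most times are slow. One functional gives both facts. Put $w_0=1$ and $w_i=w$ for $i=\pm1,\pm2$.

A \emph{plain state} is a vector of five markers $\bx=(x_{-2},\dots,x_2)\in\G^5$. Its energy is
\[
E_n(\bx)=\sum_iw_iU_n^{p_i}(x_i).
\]
A \emph{marked state} is a tuple $(\bx,i,j,\alpha,y)$ with $\alpha\in\mathcal H$, $y\in\G$ and $x_i\le y\le x_j$. Its prominence and energy are
\[
\pr_n=U_n^\alpha(y)-\max\{U_n^\alpha(x_i),U_n^\alpha(x_j)\},\qquad
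E_n=E_n(\bx)-\kappa(\pr_n-b).
\]
Marked states reward a hump of the height function between two markers. Let
\[
Z_n=\sum_{\text{all states}}e^{-\beta E_n},\qquad\Theta_n=-\beta^{-1}\log Z_n .
\]
Keeping a single plain state gives
\begin{equation}\label{Thup}
\Theta_n\le\sum_iw_i\,m_n(p_i)+C\iota .
\end{equation}
At time $0$, assumption \eqref{seed} yields $U_0^{p_i}(x)\ge(m_a(p_i)-Cw)D_0+2w|x|$. Moreover $\kappa\,\pr_0\le w\sum_iw_i|x_i|$. So every state has energy at least $(1-Cw)D_0+w\sum_iw_i|x_i|$. The number of marked states over $\bx$ grows at most linearly in $|\bx|$. Therefore, for large $D_0$,
\begin{equation}\label{Th0}
\Theta_0\ge(1-Cw)D_0 .
\end{equation}

Consider the event
\[
\mathcal R_n=\big\{|m_n(p)-D_nm_a(p)|\le\sqrt w\,D_n\text{ for all }p\in[b,1-b]\big\}.
\]

\begin{Lemma}\label{lyap}
Let $g_n=\delta$ if $n$ is slow and $g_n=\kappa$ otherwise. On $\mathcal R_n$,
\[
\E\big[e^{-\beta\Theta_{n+1}}\,\big|\,\F_n\big]\le e^{-\beta(\Theta_n+g_n\tau-C\omega\tau)} .
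\]
\end{Lemma}

\begin{proof}
{\bf Step 1: marked states gain $\kappa\tau$.}
We have $W\ge0$ on each interval $[p_l-b,p_l+b]$. Corollary \ref{step}(a) provides points $x_l'$ with
\[
U^{p_l}_{n+1}(x_l)\ge U_n^{p_l}(x_l')+b|x_l'-x_l|-\err .
\]
This implies $U^\alpha_{n+1}(x_l)\ge U^\alpha_n(x_l')-|x_l'-x_l|-\err$ for the same error. Since $W(\alpha,\cdot)=-1$, Corollary \ref{step}(b) provides $y'$ with
\[
U^\alpha_{n+1}(y)\le U^\alpha_n(y')-\tau+\err .
\]
As $\kappa\le wb$, the displacement terms have a non-negative total. Thus
\[
E_{n+1}(\bx,i,j,\alpha,y)\ge E_n(\bx',i,j,\alpha,y')+\kappa\tau-2\sum\err,
\]
with six errors in the sum.

If the order $x_i'\le y'\le x_j'$ fails, then $y'$ is within $4r\le b$ of $x_i'$ or of $x_j'$. The expression $\pr_n$ is then at most $b$, and we may replace the energy on the right by $E_n(\bx')$. In both cases the right side is the energy of a state, and the number of marked states leading to a given one is a counting factor. By H\"older's inequality and the choice of $\beta$, marked states contribute at most $e^{-\beta(\kappa-C\omega)\tau}Z_n$ to $\E[Z_{n+1}|\F_n]$.

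\medskip\noindent{\bf Step 2: plain states.}
Apply Corollary \ref{step}(a) with $\mu=0$ and $q=W(p_l,\be_n(x_l))$. Replacing $x_l$ by $x_l'$ in this value costs $Cr\le C\omega$. Plain states therefore contribute at most
\begin{equation}\label{plain}
e^{C\beta\omega\tau}\sum_{\bx}e^{-\beta(E_n(\bx)+\tau J(\bx))},
\end{equation}
where
\[
J(\bx)=\delta A_a(\be_n(x_0))+wB(\be_n(x_{-1}))+wB(\be_n(x_1))\ge0 .
\]

\medskip\noindent{\bf Step 3: exceptional plain states.}
Call $\bx$ \emph{regular} if it has the following three properties at time $n$:
\begin{itemize}
\item[(i)] $u^-(x_i),\bar u^-(x_i)\le p_i+b$ and $u^+(x_i),\bar u^+(x_i)\ge p_i-b$ for every $i$;
\item[(ii)] $x_{-1}\le-\ell$ and $x_1\ge\ell$;
\item[(iii)] every marked state over $\bx$ has $\pr_n<2b$.
\end{itemize}
We claim that the other plain states have total weight $\sum e^{-\beta E_n}\le Ce^{-\beta\kappa\tau}Z_n$.

If one of the inequalities in (i) fails, a shift of $x_i$ by $\pm1$ or $\pm\ell$ lowers the energy by at least $wb$, and this shift is injective. If (iii) fails, a marked state over $\bx$ has energy lower by at least $\kappa b$. Both gains exceed $\kappa\tau$.

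For (ii), note that $m_n(a)\ge m_n(p_1)+9bD_n$ on $\mathcal R_n$. Hence
\[
U_n^{p_1}(x)=U_n^a(x)-10bx\ge m_n(p_1)+9bD_n-10bx .
\]
The weight of the states with $x_1<\ell$, divided by $Z_n$, is therefore exponentially small in $D_0$. The marker $x_{-1}$ is treated symmetrically. This proves the claim.

\medskip\noindent{\bf Step 4: regular states.}
We show that every regular $\bx$ satisfies
\begin{equation}\label{claim}
A_a(\be_n(x_0))=1,\qquad\text{and}\qquad B(\be_n(x_{\pm1}))=1\ \text{ or }\ x_{\pm2}\in Q_n^\pm
\end{equation}
for both signs.

Property (iii) excludes the following situation, which we call a \emph{hump} at level $\alpha\in\mathcal H$. There are two markers and lengths $\ell_1,\ell_2\in\{1,\ell\}$ with $x_j-x_i\ge\max\{\ell_1,\ell_2\}$, such that the mean slope is at least $\alpha+2b$ on $[x_i,x_i+\ell_1]$ and at most $\alpha-2b$ on $[x_j-\ell_2,x_j]$. Indeed, whichever of the points $x_i+\ell_1$, $x_j-\ell_2$ has the larger value of $U_n^\alpha$ would have prominence at least $2b$.

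Suppose $x_0\le0$. Then $x_1-x_0\ge\ell$ and $u^-(x_1)\le a+11b$. As there is no hump at level $a+13b$, we get $\bar u^+(x_0)<a+15b$. If $x_0\ge0$, we get $\bar u^-(x_0)>a-15b$ by symmetry. Together with (i), this gives $A_a(\be_n(x_0))=1$.

For the second assertion it suffices to treat the upper sign. We have $u^+(x_{-1})\ge a-11b\ge7b$, and there is no hump at level $5b$. Hence $u^-(x_1)>3b$. Suppose that $B(\be_n(x_1))<1$. Then $u^+(x_1)>1-3b$. By (i), $u^+(x_2)$ and $\bar u^+(x_2)$ are at least $1-2b$, so $B(\be_n(x_2))=0$. There are three cases.
\begin{itemize}
\item $x_2\ge x_1+1$. There is no hump at level $1-5b$, so $u^-(x_2)>1-7b$. Then every $A_{a'}$ vanishes at $x_2$.
\item $|x_2-x_1|<1$. Then $\bar u^-(x_2)\le\bar u^-(x_1)+1/\ell\le a+12b$. For $a'>a$ we obtain $\bar u^-(x_2)\le a'-20b$ and $\bar u^+(x_2)\ge a'+20b$. So $A_{a'}$ vanishes at $x_2$.
\item $x_2\le x_1-1$. Since $u^+(x_2)\ge1-2b$ and $u^-(x_1)\le a+11b$, there is a hump at level $a+13b$. This case is impossible.
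\end{itemize}
Thus $x_2\in Q_n^+$, and \eqref{claim} is proved.

\medskip\noindent{\bf Step 5: conclusion.}
By \eqref{claim}, $J\ge\delta$ on regular states. Their contribution to the sum in \eqref{plain} is at most $e^{-\beta\delta\tau}Z_n$.

Suppose that $n$ is not slow, say $\pi_n^+(Q_n^+)<e^{-\beta\kappa\tau}$. By \eqref{claim}, a regular state has $J\ge w\ge\kappa$ or $x_2\in Q_n^+$. The weights of plain states factorize, and the normalized law of $x_2$ is $\pi_n^+$. So regular states now contribute at most $2e^{-\beta\kappa\tau}Z_n$. Adding the bounds from Steps 1 and 3 proves the lemma.
\end{proof}

\subsection{Closing the estimates}

Let $n_*$ be the first $n$ for which $\mathcal R_n$ fails. Lemma \ref{lyap}, \eqref{max} and \eqref{Th0} give, with high probability,
\[
\Theta_n\ge(1-Cw)D_n+(\kappa-\delta)\tau N_n\qquad\text{for all }n\le n_* .
\]
On the other hand, \eqref{Thup} and \eqref{upper} give $\Theta_n\le m_n(a)+CwD_n\le CD_n$. Since $\delta=w\kappa$, it follows that
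\[
m_n(a)\ge(1-Cw)D_n,\qquad\delta\tau N_n\le CwD_n .
\]
The first inequality, \eqref{far} and concavity bound $m_n$ from below. The second inequality and \eqref{upper} bound it from above. We obtain
\begin{equation}\label{hull}
|m_n(p)-D_nm_a(p)|\le CwD_n\qquad\text{for }p\in[b,1-b],\ n\le n_* .
\end{equation}
For small $w$ we have $Cw<\sqrt w$, so \eqref{hull} implies $\mathcal R_n$. Hence, with high probability, $n_*=\infty$ and \eqref{hull} holds for all $n$.

\subsection{The shape of the height function}

Estimates \eqref{far} and \eqref{hull} give
\[
U_n(x)\ge\varphi_a(D_n,x)-Cw(D_n+|x|).
\]
For the upper bound, let $X$ minimize $U_n^{a/2}$. Then $m_n(p)\le m_n(a/2)-(p-a/2)X$ for every $p$. Taking $p=a$ and $p=b$ and using \eqref{hull}, we find $X=-D_n/a+O(wD_n)$, and then $U_n(X)=O(wD_n)$. Since $U_n$ has slopes in $[0,1]$, this and the symmetric statement yield
\begin{equation}\label{out}
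U_n\le\varphi_a(D_n,\cdot)+CwD_n\qquad\text{outside }I_n=\Big[-\frac{D_n}a,\frac{D_n}{1-a}\Big].
\end{equation}

To treat the interval $I_n$, put $\Psi_n=\sum_{x\in\G\cap I_n}e^{\beta(U^a_n(x)-D_n)}$. We have $W(a,\cdot)\le\delta$, so Corollary \ref{step}(b) applies with $p=a$ and $q=\delta$. For $x\in I_{n+1}$, the point $x'$ is within distance $1$ of $I_n$. Let $C'$ denote constants independent of $n$ and $D_0$. On the event \eqref{out},
\[
\E[\Psi_{n+1}|\F_n]\le e^{C\beta\omega\tau}\big(\Psi_n+C'e^{C\beta wD_n}\big).
\]
Also $\Psi_0\le C'D_0e^{C\beta wD_0}$. Hence the expectation of $\Psi_n$, on the event that \eqref{out} has held at all earlier times, is at most $C'(n+D_0)e^{C\beta wD_n}$. Markov's inequality and a union bound over $n$ show that, with high probability, $U_n^a\le D_n+CwD_n$ on $I_n$ for all $n$. We have proved the following.

\begin{mdframed}
\begin{Proposition}[Persistence]\label{persist}
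Let the rates be admissible and let $a\in\A$. If \eqref{seed} holds, then with probability tending to $1$ as $D_0\to\infty$,
\[
|U_n(x)-\varphi_a(D_n,x)|\le Cw(D_n+|x|)\qquad\text{for all }n\ge0,\ x\in\R .
\]
\end{Proposition}
\end{mdframed}

\section{Failure of the hydrodynamic limit}\label{fail}

Fix $D_0$ so large that the probability in Proposition \ref{persist} is at least $\frac12$. The function $h^a(x)=\lfloor R\varphi_a(D_0,x/R)\rfloor$, $x\in\Z$, is a height function whose rescaling satisfies \eqref{seed}. We show that \eqref{seed} is reached from Riemann data with positive probability. An additive constant in the height plays no role in what follows.

Let $(\rho_-,\rho_+)=(0,1)$. The process is then a Markov chain on the countable set of integer height functions that equal $x_+$ outside a finite set. It is irreducible because all rates are positive. So it is at $h^a$ at time $1$ with positive probability, and we restart it there.

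Let $0<\rho_-<w$ and $1-w<\rho_+<1$. With positive probability the following three independent events occur:
\begin{itemize}
\item on the sites of $RI_0$, the configuration $\eta_0$ equals the increments of $h^a$;
\item for every $n$, the first $n$ sites to the left of this interval contain at most $wn$ particles;
\item for every $n$, the first $n$ sites to its right contain at most $wn$ holes.
\end{itemize}
Indeed, the last two events say that a random walk with negative drift never becomes positive. On their intersection \eqref{seed} holds at time $0$.

In both cases the conclusion of Proposition \ref{persist} holds with positive probability. By the Poisson bound and the Borel--Cantelli lemma, almost surely for all large $n$,
\[
\sup_{n\tau\le t\le(n+1)\tau}|U(t,x)-U_n(x)|\le w(D_n+|x|)\qquad\text{for all }x .
\]
Finally, divide the rates by $\Gamma$. The function $c_*=c_R/\Gamma$ satisfies $|c_*-1|\le C/\sqrt R$ and preserves all $\nu_\rho$ by Proposition \ref{inv}. In the new time variable the plateau rises with speed $v=\delta/\Gamma$. Given $\varepsilon>0$, choose $w$ small and then $R$ large, and put $\varepsilon'=\omega/\Gamma$. This gives the main result.

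\begin{mdframed}
\begin{Theorem}\label{main}
Let $\A\subset(0,1)$ be finite and let $\varepsilon\in(0,1)$. There exist numbers $v,\varepsilon'>0$ and a local function $c_*$ with $|c_*-1|\le\varepsilon$ such that the following holds.
\begin{itemize}
\item[(1)] The process \eqref{gen} with rates $c_*$ preserves every Bernoulli measure $\nu_\rho$.
\item[(2)] Let $c$ be any local function with $|c-c_*|\le\varepsilon'$, for instance $c=c_*$. Start the process with rates $c$ from Riemann data with
\[
(\rho_-,\rho_+)=(0,1)\qquad\text{or}\qquad0<\rho_-<\varepsilon',\quad1-\varepsilon'<\rho_+<1 .
\]
Then for every $a\in\A$, with positive probability,
\[
\limsup_{t\to\infty}\ \sup_{x\in\Z}\ \frac{\big|h_t(x)-\max\{0,\,ax+vt,\,x\}\big|}{vt+|x|}\le\varepsilon .
\]
\end{itemize}
\end{Theorem}
\end{mdframed}

\begin{mdframed}
\begin{Corollary}\label{nolimit}
There is a process \eqref{gen} with positive rates of finite range, preserving all Bernoulli measures, and there are Riemann data, for which
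\[
\frac1N\sum_x\eta_N(x)\,\delta_{x/N}
\]
does not converge vaguely in probability to a deterministic limit along any subsequence.
\end{Corollary}
\end{mdframed}

\begin{proof}
Take $\A=\{\frac14,\frac12\}$ and $\varepsilon=\frac1{100}$. Let $X_N$ be the number of particles in $[-4vN,-2vN]$ at time $N$, divided by $vN$. On the event of Theorem \ref{main} for $a=\frac14$ we have $\liminf X_N\ge\frac12-8\varepsilon$. On the event for $a=\frac12$ we have $\limsup X_N\le8\varepsilon$. Both events have positive probability, so no subsequence of $X_N$ converges in probability to a constant. A deterministic vague limit would have density at most $1$, and so would force such convergence.
\end{proof}

\section{Concluding remarks}\label{concl}

Locality, ergodicity and product equilibria do not imply a law of large numbers in the Euler scaling, even with one species in one dimension. By Theorem \ref{main}, the plateau density can be made to approximate any of a prescribed finite set of values. By Proposition \ref{persist}, a change of the initial configuration on finitely many sites selects any one of these outcomes with probability close to $1$. No admissibility criterion formulated in terms of the macroscopic data alone can therefore describe such a process.

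By Lemma \ref{drift}, the flux of $c_*$ differs from $-\Gamma^{-1}W(\rho,(\rho,\rho,\rho,\rho))$ by at most $Cwv$. In particular $j(a)=-v(1+O(w))$ for $a\in\A$. So each profile \eqref{prof} satisfies the Rankine--Hugoniot conditions up to a small error, while its shocks violate Oleinik's condition at the densities $a\pm10b$.

The theorem has limits. It confines the profile to a small neighbourhood of \eqref{prof} and does not assert convergence on these events. Their probabilities are positive but may be very small, and other outcomes are not excluded. The range of the rates is finite but large. The flux has many inflection points, so the result says nothing about convex or concave fluxes.

\appendix
\section{Appendix}\label{app}

We prove the identity $\Delta G=\Pi\circ\sigma_1-\Pi$ used in Proposition \ref{inv}. Let $\eta^{[j]}$ be $\eta$ with site $j$ deleted: $\eta^{[j]}(y)=\eta(y)$ for $y<j$, and $\eta^{[j]}(y)=\eta(y+1)$ for $y\ge j$. Then
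\[
\eta^{[0]}=\zeta^{\eta(1)},\qquad\eta^{[1]}=\zeta^{\eta(0)},\qquad\sigma_1\eta^{[1]}=(\sigma_1\eta)^{[0]} .
\]
Put $F_y(\eta)=F(\sigma_y\eta^{[0]})$. For $n$ large, \eqref{rates} gives
\[
\Delta G=\sum_{|y|\le n}\big(F_y-F_{y-1}\circ\sigma_1\big)
=\sum_{|y|\le n}\big(F_y-F_y\circ\sigma_1\big)+\big(F_n-F_{-n-1}\big)\circ\sigma_1 .
\]
Since $F$ is local, $F_n=F\circ\sigma_{n+1}$ and $F_{-n-1}=F\circ\sigma_{-n-1}$. The identity therefore holds with
\[
\Pi=\sum_{y=-n}^{n+1}F\circ\sigma_y-\sum_{|y|\le n}F_y .
\]

\end{document}
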